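\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}

\title{Finiteness of Fourier-Mukai partners up to $K$-equivalence: threefolds which are not Calabi-Yau}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Kawamata conjectured that a smooth projective variety has finitely many Fourier-Mukai partners, and Lesieutre found a counterexample in dimension three. We prove that the conjecture holds up to $K$-equivalence for every complex threefold which is not Calabi-Yau, and for every $n$-fold with $K^{n-2}$ numerically nonzero. The main step is valid for all smooth projective varieties: the partners of a given variety are fibered over a common base, with derived equivalent $K$-trivial generic fibers.
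\end{abstract}

\section{Introduction}

The bounded derived category $D(X)$ of a smooth complex projective variety knows the canonical bundle through its Serre functor, and most of what it is known to remember about $X$ comes from there. Call $Y$ a Fourier-Mukai partner of $X$, or simply a partner, if $Y$ is smooth projective and $D(Y)\cong D(X)$. When $K_X$ or $-K_X$ is ample, $X$ is its only partner \cite{BO}. In general two constructions produce other partners. One is birational and consists in performing flops \cite{Br}. The other starts from a fibration with $K$-trivial fibers and replaces the fibers by moduli spaces of sheaves on them, for example a genus one fibration by another torsor under its Jacobian.

The first construction preserves the $K$-equivalence class. Recall that $Y$ and $Y'$ are $K$-equivalent if there are birational morphisms from a smooth projective variety $V$ to $Y$ and $Y'$ with $K_{V/Y}=K_{V/Y'}$. The following result describes a situation where the second construction cannot occur.

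\begin{theo}[Kawamata \cite{Ka02}]\label{theokaw}
If $K_X$ or $-K_X$ is big, every partner of $X$ is $K$-equivalent to $X$.
\end{theo}

In the same paper, Kawamata conjectured that any $X$ has finitely many partners up to isomorphism. This is true for surfaces \cite{BM}, \cite{Ka02} and among abelian varieties \cite{Or02}, and the set of partners is always countable \cite{AT}. However, Lesieutre \cite{Le} showed that the blow-up of $\mathbb{P}^3$ at eight very general points has infinitely many partners. His partners are obtained from one another by flops. What remains open is therefore finiteness up to birational equivalence or, more strongly, up to $K$-equivalence.

We write $K_X^j\equiv 0$ if $K_X^j\cdot T=0$ for all subvarieties $T\subset X$ of dimension $j$. A Calabi-Yau threefold is a smooth projective threefold with $K_X\cong\cO_X$ and $H^1(X,\cO_X)=0$. Our main result is the following.

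\begin{theo}\label{theomain}
Let $X$ be a smooth complex projective variety of dimension $n\geq 3$. The Fourier-Mukai partners of $X$ fall into finitely many $K$-equivalence classes, hence finitely many birational classes, in each of the following cases:

(a) $K_X^{n-2}\not\equiv 0$;

(b) $n=3$ and $X$ is not Calabi-Yau.
\end{theo}

No positivity is assumed in (a). In particular the theorem covers all uniruled threefolds, for which it may happen that no nonzero multiple of $K_X$, positive or negative, has a section. It rests on a structure theorem which needs no hypothesis at all. By an almost holomorphic fibration we mean a rational map which restricts, on suitable dense open sets of the source and the target, to a smooth projective morphism with connected fibers.

\begin{theo}\label{theofib}
Let $X$ be a smooth complex projective variety. There is an almost holomorphic fibration $X\dashrightarrow Z$, with generic fiber $F$ over $k=\C(Z)$, having the following properties.

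(1) $K_F\equiv 0$, and $K_X^j\equiv 0$ for all $j>\dim Z$.

(2) Any equivalence $\Phi:D(Y)\to D(X)$ determines an almost holomorphic fibration $Y\dashrightarrow Z$, whose generic fiber $F_\Phi$ is a Fourier-Mukai partner of $F$ over $k$.

(3) If $\Phi':D(Y')\to D(X)$ is another equivalence, and $F_\Phi$, $F_{\Phi'}$ are birational over $k$, then $Y$ and $Y'$ are $K$-equivalent.
\end{theo}

Thus the conclusion of Theorem \ref{theokaw} holds for every variety without an almost holomorphic fibration in $K$-trivial varieties of positive dimension. In general, finiteness up to $K$-equivalence is reduced to a question on $K$-trivial varieties over function fields. We answer this question in dimension at most two. We do not treat Calabi-Yau threefolds, for which $Z$ may be a point.

The closest earlier result is due to Toda \cite{To}. He restricts an equivalence to intersections of pluricanonical divisors and describes in this way the partners of threefolds of positive Kodaira dimension; see also \cite{LO} for equivalences over the canonical model. That method requires sections of multiples of $K_X$. For surfaces, Bridgeland and Maciocia \cite{BM}, Kawamata \cite{Ka02} and Uehara \cite{Ue} extract an elliptic fibration from the support of a kernel. We also work with supports, but we apply Campana's quotient construction to several partners simultaneously, and the functions on the quotient take the place of pluricanonical sections.

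Section \ref{secprel} collects the facts we need on kernels. Theorem \ref{theofib} is proved in Section \ref{secfib}. Parts (a) and (b) of Theorem \ref{theomain} are proved in Sections \ref{sectwist} and \ref{secirr} respectively.

\section{Kernels and chains of subvarieties\label{secprel}}

\subsection{Kernels and their supports}

Let $X$, $Y$ be smooth projective geometrically connected varieties over a field $k$ of characteristic $0$. Equivalences are always exact and $k$-linear. By Orlov's theorem \cite{Or03}, an equivalence $\Phi:D(Y)\to D(X)$ has the form $Rp_{X*}(p_Y^*(\cdot)\otimes\cE)$ for a kernel $\cE\in D(Y\times X)$. The following facts are standard (see \cite{Hu}, \cite{Or02}). The two varieties have the same dimension $n$ and their canonical bundles have the same order. One has $\End(\cE)=k$, the inverse of $\Phi$ has kernel $\cE^\vee\otimes p_X^*K_X[n]$, and
\begin{equation}\label{eqserre}
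\cE\otimes p_Y^*K_Y\cong \cE\otimes p_X^*K_X.
\end{equation}
A kernel defines an equivalence if and only if it does so after a given extension of $k$.

\begin{lemm}[{see \cite[Section 6.1]{Hu}}]\label{lesupp}
Assume $k=\C$ and let $W=\Supp\cE$.

(i) The fiber of $W$ over $y\in Y$ is $\Supp\Phi(\cO_y)$, and its fiber over $x\in X$ is $\Supp\Phi^{-1}(\cO_x)$. These fibers are nonempty and connected.

(ii) The line bundles $p_Y^*K_Y$ and $p_X^*K_X$ have the same degree on any complete curve mapping to $W$.
\end{lemm}

As in \cite{Ka02}, numerical information of this kind is enough to get $K$-equivalence.

\begin{lemm}\label{leK}
Let $a:V\to Y$ and $b:V\to Y'$ be birational morphisms of smooth complex projective varieties. If $a^*K_Y\equiv b^*K_{Y'}$, then $K_{V/Y}=K_{V/Y'}$.
\end{lemm}

\begin{proof}
The divisor $\Delta=K_{V/Y'}-K_{V/Y}$ is numerically trivial and $a_*\Delta$ is effective. By the negativity lemma \cite[Lemma 3.39]{KM}, $\Delta$ is effective. By symmetry, so is $-\Delta$.
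\end{proof}

If $K_X$ has finite order $r$, a trivialization $s$ of $K_X^{\otimes r}$ defines the canonical cover $\pi_X:X_s=\Spec\bigoplus_{i\in\Z/r}K_X^{\otimes i}\to X$. Over a nonclosed field it depends on $s$. The next lemma is due to Bridgeland and Maciocia \cite{BMq} over $\C$. We give the proof in order to keep track of the field.

\begin{lemm}\label{lecover}
Assume that $K_X$ has order $r$, that $k$ contains the $r$-th roots of unity, and that $D(Y)\cong D(X)$. For any trivialization $s$ of $K_X^{\otimes r}$, there is a trivialization $s'$ of $K_Y^{\otimes r}$ such that $D(Y_{s'})\cong D(X_s)$.
\end{lemm}

\begin{proof}
Let $M=p_Y^*K_Y\otimes p_X^*K_X^{-1}$. A choice of $s'$ trivializes $M^{\otimes r}$ and defines a cyclic cover $\nu:V\to Y\times X$, with $V=(Y_{s'}\times X_s)/\mu_r$. By (\ref{eqserre}),
$$\End(\nu^*\cE)=\bigoplus_{i\in\Z/r}\Hom(\cE,\cE\otimes M^{\otimes i})\cong k[\theta]/(\theta^r-\lambda)$$
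for some $\lambda\in k^*$. Rescaling $s'$, we get $\lambda=1$. Then $\nu^*\cE$ is a sum of $r$ nonzero objects. Since $\nu_*\nu^*\cE\cong\cE^{\oplus r}$ and $\End(\cE)=k$, any one of them, say $\cE_1$, satisfies $\nu_*\cE_1\cong\cE$.

Let $\widetilde\Phi$ be the functor whose kernel is the pull-back of $\cE_1$ to $Y_{s'}\times X_s$. As $Y_{s'}\times X_s$ is the fiber product of $V$ and $Y_{s'}\times X$ over $Y\times X$, base change gives $\pi_{X*}\widetilde\Phi\cong\Phi\,\pi_{Y*}$. The same construction applied to $\cE_1^\vee\otimes\nu^*p_X^*K_X[n]$ gives a functor $\widetilde\Psi$ with $\pi_{Y*}\widetilde\Psi\cong\Phi^{-1}\pi_{X*}$.

Over $\overline k$, the functor $\widetilde\Psi\widetilde\Phi$ thus sends the structure sheaf of a point to that of a point in the same fiber of $\pi_Y$. Its kernel is therefore a line bundle on the graph of a morphism over $Y$ (see the proof of \cite[Corollary 5.23]{Hu}). This morphism is a deck transformation, so $\widetilde\Psi\widetilde\Phi$ is an equivalence. The same holds for $\widetilde\Phi\widetilde\Psi$, hence $\widetilde\Phi$ is an equivalence.
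\end{proof}

\subsection{Quotients by chains}

Let $X$ be a smooth complex projective variety, $T$ a projective scheme which may be disconnected, and $W\subset T\times X$ a closed subset whose fibers $W_t\subset X$ are connected. Say that two points of $X$ are $W$-equivalent if they are equal or lie on a connected finite union of sets $W_t$. We will use the following theorem.

\begin{theo}[{\cite{Ca}, \cite[Theorem IV.4.16]{Ko}}]\label{theoquot}
There exist a dense open set $X^0\subset X$ and a proper surjective morphism from $X^0$ to a variety, each fiber of which is a full $W$-equivalence class of $X$.
\end{theo}

\section{The fibration attached to a derived category\label{secfib}}

Fix a smooth complex projective variety $X$ of dimension $n$. A \emph{marking} is a pair $\alpha=(X_\alpha,\Phi_\alpha)$, where $X_\alpha$ is smooth projective and $\Phi_\alpha:D(X_\alpha)\to D(X)$ is an equivalence. For two markings, let $W_{\alpha\beta}\subset X_\alpha\times X_\beta$ be the support of the kernel of $\Phi_\beta^{-1}\Phi_\alpha$. By Lemma \ref{lesupp}, $W_{\beta\alpha}$ is the transpose of $W_{\alpha\beta}$, and
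\begin{equation}\label{eqW}
(x,y)\in W_{\alpha\beta}\iff \Hom^*(\Phi_\alpha\cO_x,\Phi_\beta\cO_y)\neq 0.
\end{equation}
If $S$ is a finite set of markings, the sets $W_{\alpha\beta}$, for $\alpha,\beta\in S$, generate an equivalence relation on $\bigsqcup_{\alpha\in S}X_\alpha$. We call its classes the $S$-classes. Theorem \ref{theofib} will follow from the next proposition.

\begin{prop}\label{propfib}
There exist a smooth affine variety $U$ and, for each $\alpha\in S$, a dense open set $X^0_\alpha\subset X_\alpha$ with a smooth projective morphism $f_\alpha:X_\alpha^0\to U$ with connected fibers, such that the following hold for all $\alpha,\beta\in S$.

(1) For each $u\in U$, the set $\bigsqcup_{\gamma\in S}f_\gamma^{-1}(u)$ is an $S$-class.

(2) The pull-backs of $K_{X_\alpha}$ and $K_{X_\beta}$ are numerically equivalent on the closure $V_{\alpha\beta}$ of $X_\alpha^0\times_UX_\beta^0$ in $X_\alpha\times X_\beta$.

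(3) The generic fibers of $f_\alpha$ and $f_\beta$ are derived equivalent over $\C(U)$.
\end{prop}

We first show that Theorem \ref{theoquot} applies to each $X_\alpha$. For $y\in X_\beta$, put
$$\Sigma_\alpha(y)=\Supp\Phi_\alpha^{-1}\Phi_\beta\cO_y\subset X_\alpha .$$
These sets are the fibers of $\bigsqcup_\beta W_{\beta\alpha}\to\bigsqcup_\beta X_\beta$. They are nonempty and connected.

\begin{lemm}\label{letrace}
Every $S$-class meets $X_\alpha$. Two points of $X_\alpha$ are in the same $S$-class if and only if they lie on a connected finite union of sets $\Sigma_\alpha(y)$, with $y\in\bigsqcup_{\beta\in S}X_\beta$.
\end{lemm}

\begin{proof}
The set $\Sigma_\alpha(y)$ is contained in the $S$-class of $y$. This proves the first statement and the ``if'' part. Conversely, let $(y,y')\in W_{\beta\beta'}$. Applying $\Phi_\alpha^{-1}$ to (\ref{eqW}), we find a nonzero morphism between shifts of two complexes with supports $\Sigma_\alpha(y)$ and $\Sigma_\alpha(y')$. These supports must therefore meet. As $\Sigma_\alpha(x)=\{x\}$ for $x\in X_\alpha$, a chain joining two points of $X_\alpha$ in $\bigsqcup_\beta X_\beta$ gives the required connected union.
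\end{proof}

\begin{lemm}\label{lebase}
There exist $U$ and morphisms $f_\alpha$ as in Proposition \ref{propfib} satisfying (1).
\end{lemm}

\begin{proof}
Theorem \ref{theoquot} and Lemma \ref{letrace} give proper morphisms $f_\alpha:X^0_\alpha\to U_\alpha$ whose fibers are traces of $S$-classes on $X_\alpha$. The closed set $B_\alpha=X_\alpha\setminus X_\alpha^0$ is also a union of such traces. Hence the $S$-class of $y\in X_\beta$ meets $B_\alpha$ if and only if $\Sigma_\alpha(y)$ does. The set of these points $y$ is the image of $W_{\beta\alpha}\cap(X_\beta\times B_\alpha)$, so it is closed. It is not all of $X_\beta$, because the class of a point of $X_\alpha^0$ meets $X_\beta$.

Remove all these closed sets, and shrink the $U_\alpha$ accordingly. Now every $U_\alpha$ parametrizes the same set of $S$-classes. The resulting bijection between $U_\alpha$ and $U_\beta$ has a closed graph, namely the image of $W_{\alpha\beta}\cap(X^0_\alpha\times X^0_\beta)$ under the proper map $f_\alpha\times f_\beta$. As we are in characteristic $0$, this bijection is an isomorphism between dense open sets. Shrinking again, we identify all the $U_\alpha$ with one smooth affine variety $U$, over which all the $f_\alpha$ are smooth. Their fibers are connected by Lemma \ref{letrace}.
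\end{proof}

\begin{lemm}\label{lecan}
These morphisms satisfy (2).
\end{lemm}

\begin{proof}
For a sequence $\alpha=\alpha_0,\alpha_1,\ldots,\alpha_l=\beta$ in $S$, consider the closed set
$$P=\{(x_0,\ldots,x_l):\ (x_i,x_{i+1})\in W_{\alpha_i\alpha_{i+1}}\ \text{for all }i\}\subset\prod_iX_{\alpha_i}.$$
By (1), the irreducible variety $X^0_\alpha\times_UX^0_\beta$ is covered by the images of these countably many sets in $X_\alpha\times X_\beta$. The images are closed, so one of them contains $V_{\alpha\beta}$. Any irreducible curve in $V_{\alpha\beta}$ is then the image of an irreducible curve $C$ in the corresponding set $P$. By Lemma \ref{lesupp}(ii), the pull-backs of $K_{X_{\alpha_i}}$ and $K_{X_{\alpha_{i+1}}}$ have the same degree on $C$ for every $i$.
\end{proof}

\begin{lemm}\label{lelin}
These morphisms satisfy (3).
\end{lemm}

\begin{proof}
Let $\cE$ be the kernel of $\Phi_\beta^{-1}\Phi_\alpha$ and $\cE^0$ its restriction to $X_\alpha^0\times X_\beta^0$. By (1), the support of $\cE^0$ is
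$$W^0=W_{\alpha\beta}\cap(X_\alpha^0\times X_\beta)=W_{\alpha\beta}\cap(X_\alpha\times X_\beta^0)\subset X^0_\alpha\times_UX^0_\beta .$$
It is proper over both factors. The inverse kernel has the same support, so the two convolutions of these kernels commute with restriction to the open sets. Thus $\cE^0$ is invertible for convolution, and defines an equivalence $\Phi^0:D(X^0_\alpha)\to D(X^0_\beta)$.

Let $A=\cO(U)=\cO(X^0_\alpha)=\cO(X^0_\beta)$. We claim that $\Phi^0$ is $A$-linear. Convolution with $\cE^0$ is an equivalence between the quasi-coherent derived categories of $X_\beta^0\times X_\beta^0$ and $X_\alpha^0\times X_\beta^0$. It is linear over the functions on the second factor, and it sends the structure sheaf of the diagonal to $\cE^0$. Hence $b\mapsto p_\beta^*b$ is an isomorphism from $A$ onto $\End(\cE^0)$. Given $a\in A$, there is therefore $b\in A$ such that $p_\alpha^*a-p_\beta^*b$ acts as zero on $\cE^0$. This function kills the cohomology sheaves of $\cE^0$, so it vanishes at all points of $W^0$. Since $W^0$ lies in the fiber product and maps onto $U$, we get $a=b$. The claim follows.

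Let $F_\alpha$ be the generic fiber of $f_\alpha$. By flat base change, restriction to $F_\alpha$ tensors the spaces of morphisms with $\C(U)$ over $A$. The category $D(F_\alpha)$ is the quotient of $D(X^0_\alpha)$ by the objects which restrict to zero, that is, by those whose identity is killed by a nonzero element of $A$. An $A$-linear equivalence preserves this condition. Therefore $\Phi^0$ induces a $\C(U)$-linear equivalence $D(F_\alpha)\cong D(F_\beta)$.
\end{proof}

The last three lemmas prove Proposition \ref{propfib}.

\begin{proof}[Proof of Theorem \ref{theofib}]
Among the finite sets of markings containing $o=(X,\mathrm{id})$, choose one, $S_0$, for which $\dim U$ is minimal. Let $Z$ be a projective model of $U$, and take for $X\dashrightarrow Z$ the map $f_o$.

Suppose that $S_0\subset S\subset S'$. The $S$-class of a point is contained in its $S'$-class, so the dimension of the base can only drop when $S$ grows. By minimality it is constant. For a general point of $X$ and for $\alpha\in S$, the traces of the two classes on $X_\alpha$ are thus irreducible of the same dimension, hence equal. It follows that, for each marking $\alpha$, Proposition \ref{propfib} gives a fibration $X_\alpha\dashrightarrow Z$ which is independent of the finite set $S\supset S_0\cup\{\alpha\}$. Statement (2) is now Proposition \ref{propfib}(3).

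For (3), let $\alpha,\beta$ be the two markings and use $S=S_0\cup\{\alpha,\beta\}$. A birational map between the generic fibers is a birational map $X_\alpha\dashrightarrow X_\beta$ whose graph lies in $V_{\alpha\beta}$. We conclude by Proposition \ref{propfib}(2) and Lemma \ref{leK}, applied to a desingularization of the graph.

It remains to prove (1). Write $V=V_{oo}\subset X\times X$, so that $p_1^*K_X\equiv p_2^*K_X$ on $V$. If $C$ is a curve in a fiber of $f_o$ and $x\in C$, then $C\times\{x\}\subset V$, so $K_X\cdot C=0$. The fibers over $U$ have numerically trivial canonical bundle, and hence so has $F$.

Finally, choose a subvariety $Z_1\subset X$ of dimension $\dim Z$ which meets $X^0_o$ and dominates $U$. The first projection maps $V\cap(X\times Z_1)$ onto $X$. Any subvariety $T\subset X$ of dimension $j$ is thus the image of a $j$-dimensional subvariety $T'\subset V\cap(X\times Z_1)$, and
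$$\deg(T'/T)\,(K_X^j\cdot T)=(p_1^*K_X)^j\cdot T'=(p_2^*K_X)^j\cdot T'.$$
The last number vanishes when $j>\dim Z_1$.
\end{proof}

\begin{rema}{\rm
The variety $V_{\alpha\beta}$ is irreducible and maps onto both factors. Proposition \ref{propfib}(2) thus shows that $K_{X_\alpha}$ is pseudo-effective if and only if $K_{X_\beta}$ is. By \cite{BDPP}, uniruledness is a derived invariant. This argument does not use abundance.}
\end{rema}

\section{Twisted forms of the generic fiber\label{sectwist}}

In this section $k$ is a finitely generated extension of $\C$, and a bar denotes extension of scalars to an algebraic closure. As $\overline k$ is abstractly isomorphic to $\C$, results on complex surfaces apply over $\overline k$. We prove the following.

\begin{prop}\label{propforms}
Let $F$ be a smooth projective geometrically connected variety over $k$, of dimension at most $2$, with $K_F\equiv0$. Then $F$ has finitely many Fourier-Mukai partners over $k$, up to isomorphism.
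\end{prop}

The partners of a curve $F$ of genus one are among the curves $\Pic^d_F$, $d\in\Z$ \cite{AKW}. These depend only on $d$ modulo the order of the torsor $F$, so they are finite in number. From now on $F$ is a surface.

The surface $\overline F$ has finitely many partners by \cite{BM}, but each of them may have infinitely many $k$-forms. We will first reduce the structure group of the relevant forms to a finite group, and then show that the corresponding torsors are unramified over a fixed base.

For the first step we use the cone theorem for surfaces \cite[Theorem 2.1]{Ka97}, \cite{Tot}, as is done for twists of $K3$ surfaces in \cite{BLvL} and for real forms in \cite{CF}. It says that, if $S$ is a smooth complex projective surface with $K_S\equiv 0$, there is a cone $\Pi\subset\Num(S)_{\mathbb{R}}$, spanned by finitely many integral nef classes, which meets the $\Aut(S)$-orbit of every ample class. The next lemma is then a case of the Siegel property (see \cite{Lo}).

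\begin{lemm}\label{lesiegel}
There is a finite subset $\Theta\subset O(\Num(S))$ such that every finite group $\Gamma$ of isometries preserving the ample cone is conjugate under $\Aut(S)$ to a group contained in $\Theta$.
\end{lemm}

\begin{proof}
Let $e_1,\ldots,e_s$ be pairwise nonproportional integral generators of $\Pi$, and let $b=(\sum e_i)^2$. After conjugation, $\Gamma$ fixes an ample class $x=\sum x_ie_i$. We number the generators so that $x_1\geq x_2\geq\cdots\geq0$. If $e_1^2>0$, put $e=e_1$ and $\mu=x_1$. Otherwise put $e=e_1+e_2$ and $\mu=x_2$. In both cases $e^2>0$ and $\mu>0$.

We may assume that $x_1\leq b\mu$, keeping $x$ invariant. Only the case $e_1^2=0$ needs an argument. If some $\gamma\in\Gamma$ moves $e_1$, then $e_1\cdot\gamma e_1\geq1$ and $x_1^2\leq x\cdot\gamma x=x^2\leq bx_1x_2$. If $\Gamma$ fixes $e_1$, we replace $x_1$ by $x_2$.

Now for all $\gamma\in\Gamma$ we have
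$$\mu^2\,(e\cdot\gamma e)\leq x\cdot\gamma x=x^2\leq bx_1^2\leq b^3\mu^2 .$$
There are finitely many possibilities for $e$. As $e^\perp$ is negative definite, only finitely many isometries satisfy $0<e\cdot\gamma e\leq b^3$.
\end{proof}

Let $N(\overline F)$ be the numerical Grothendieck group of $\overline F$. Taking norms shows that the image of $K_0(F)$ has finite index in the Galois invariants of $N(\overline F)$. We denote this index by $m(F)$. An equivalence over $k$ is compatible with extension of scalars and with the Galois action, so $m(G)=m(F)$ for every partner $G$ of $F$.

\begin{lemm}\label{lepol}
Let $G$ run through the partners of $F$ over $k$. One can choose an ample line bundle $L_G$ on each $G$ so that the pairs $(\overline G,L_G)$ fall into finitely many isomorphism classes. These pairs have finite automorphism groups.
\end{lemm}

\begin{proof}
As $\overline F$ has finitely many partners, it suffices to treat those $G$ for which $\overline G$ is in a given isomorphism class. Replacing $F$ by one of them, we may assume that $\overline G\cong\overline F$. Through such an isomorphism, the Galois action attached to $G$ defines a finite group $\Gamma$ of isometries of $\Num(\overline F)$, which preserves the ample cone. By Lemma \ref{lesiegel}, we can choose the isomorphism so that $\Gamma$ belongs to a finite list.

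For each $\Gamma$ in this list, fix an invariant integral ample class $\ell_\Gamma$. A line bundle of class $\ell_\Gamma$ defines an invariant element of $N(\overline G)$, and $m(F)$ times this element is the class of a complex on $G$. Let $L_G$ be the determinant of this complex. Its numerical class is $m(F)\ell_\Gamma$.

For $L$ ample on $\overline F$, the automorphisms preserving the isomorphism class of $L$ form a linear algebraic group. This group is finite because $\overline F$ is not uniruled. By the classification of surfaces, $\Aut^0(\overline F)$ is an abelian variety of the same dimension as $\Pic^0(\overline F)$. It therefore acts transitively on the component of $\Pic(\overline F)$ containing $L$. A numerical class consists of finitely many components, and the lemma follows.
\end{proof}

The second step is local. Let $R=\kappa[[t]]$, with $\kappa$ algebraically closed of characteristic $0$, and let $k'$ be its fraction field.

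\begin{lemm}\label{lelocal}
Let $\cF\to\Spec R$ be a smooth projective family of surfaces with generic fiber $F'$. Assume that $K_{F'}$ has finite order $r$ and that $K_{\cF/R}^{\otimes r}$ is trivial. Let $H\subset\Aut(\cF/R)$ be a finite group, and let $G'$ be the twist of $F'$ by a continuous homomorphism $c:\Gal(\overline{k'}/k')\to H$. If $D(G')\cong D(F')$ over $k'$, then $c$ is trivial.
\end{lemm}

\begin{proof}
We first reduce to $r=1$. Let $s$ be a trivialization of $K_{\cF/R}^{\otimes r}$, and let $\cF_s\to\cF$ be the corresponding \'etale cover. An element of $H$ multiplies $s$ by a unit of $R$, which is an $r$-th power. Hence all the lifts of elements of $H$ to the geometric generic fiber of $\cF_s$ are defined over $R$. They form a finite group $\widetilde H\subset\Aut(\cF_s/R)$.

By Lemma \ref{lecover}, some canonical cover $G'_{s'}$ is a partner of $F'_s$. An isomorphism $\overline{G'}\cong\overline{F'}$ with cocycle $c$ lifts to the canonical covers. The cocycle of the lift is a homomorphism to $\widetilde H$ which lifts $c$, and it suffices to show that this homomorphism is trivial. We may thus assume that $\overline{F'}$ is a $K3$ surface or an abelian surface.

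By smooth proper base change, the Galois group acts trivially on $H^*(\overline{F'},\Q_\ell)$. As $k'$ contains all roots of unity, the Mukai vector of the kernel gives an equivariant isomorphism $H^*(\overline{G'},\Q_\ell)\cong H^*(\overline{F'},\Q_\ell)$. The Galois group acts on the first space through $c$, so the image of $c$ acts trivially on cohomology. This settles the $K3$ case, since the automorphism group of a $K3$ surface acts faithfully on $H^2$ \cite[Chapter 15]{HuK3}.

In the abelian case, $\cF$ has a section and is an abelian scheme \cite[Theorem 6.14]{MFK}. The image of $c$ consists of translations, so $c\in H^1(k',F'[N])$ for some $N$, and $G'$ is the associated torsor under $F'$. The group $F'(k')=\cF(R)$ is divisible. By the Kummer sequence, $H^1(k',F'[N])\to H^1(k',F')$ is injective. It is therefore enough to show that $G'$ has a zero-cycle of degree one.

We claim that $K_0(F')\to N(\overline{F'})$ is onto. The target is generated by the class of a point, which is in the image, and by classes of line bundles. Let $L$ be a line bundle on $\overline{F'}$. The associated homomorphism $\phi_L$ to the dual abelian surface is defined over $k'$, because the Galois action on Tate modules is trivial, and it extends over $R$. The subscheme of $\Pic_{\cF/R}$ parametrizing the bundles $M$ with $\phi_M=\phi_L$ becomes isomorphic to the dual abelian scheme after a finite extension of $R$ over which $L$ is defined. It is thus smooth and surjective over $R$, and has a section. This proves the claim.

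By the equivalence, $K_0(G')\to N(\overline{G'})$ is onto as well. There is then a complex on $G'$ with the numerical class of a point. Its second Chern class is a zero-cycle of degree $-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propforms}]
By Lemma \ref{lepol}, it suffices to bound the number of partners $G$ for which $(\overline G,L_G)$ is in a given isomorphism class. We may assume that $F$ is one of them. Let $H$ be the finite \'etale $k$-group scheme of automorphisms of $F$ preserving the isomorphism class of $L_F$. The isomorphisms from $\overline F$ to $\overline G$ which match the two line bundles form an $H$-torsor $P_G$ over $k$, and $G$ is the twist of $F$ by $P_G$.

Choose a smooth complex variety $B$ with function field $k$, small enough that $F$ extends to a smooth projective family over $B$, that a trivialization of $K_F^{\otimes r}$ extends to this family ($r$ being the order of $K_F$), and that $H$ extends to a finite \'etale group scheme acting on it. This choice does not depend on $G$.

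Let $R$ be the completed strict henselization of $B$ at a point of codimension one. The group $H$ is constant over $R$, and $G$ remains a partner of $F$ over the fraction field of $R$. By Lemma \ref{lelocal}, $P_G$ is trivial over this field. Thus $P_G$ is unramified in codimension one, and by purity it extends to an \'etale $H$-torsor over $B$. There are finitely many such torsors, since $\pi_1(B(\C))$ is finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}(a)]
If $K_X^{n-2}\not\equiv0$, Theorem \ref{theofib}(1) gives $\dim F\leq2$ and $K_F\equiv 0$. By Theorem \ref{theofib}(2) and Proposition \ref{propforms}, the generic fibers $F_\Phi$ fall into finitely many isomorphism classes over $k$. We conclude by Theorem \ref{theofib}(3).
\end{proof}

\section{Irregular threefolds\label{secirr}}

Let $X$ be a threefold. If $K_X\not\equiv0$, part (a) of Theorem \ref{theomain} applies. If $K_X\equiv 0$, then $\chi(\cO_X)=0$. If moreover the irregularity $q(X)$ vanishes, this forces $H^0(X,K_X)\neq0$, so $X$ is Calabi-Yau. Part (b) is thus a consequence of the following proposition.

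\begin{prop}\label{propirr}
A smooth complex projective threefold $X$ with $K_X\equiv0$ and $q(X)>0$ has finitely many partners up to isomorphism.
\end{prop}

Below, $Y$ runs through the partners of $X$, and ``bounded'' means bounded independently of $Y$. We use twice a consequence of the Jordan-Zassenhaus theorem: a polarizable integral Hodge structure has finitely many direct summands up to isomorphism. Indeed, these summands correspond to projective modules of bounded rank over its endomorphism ring, which is an order in a semisimple algebra.

\begin{lemm}\label{leetale}
There is a finite list of varieties, each an abelian threefold or the product of an elliptic curve and a $K3$ surface, such that every $Y$ has an \'etale cover of bounded degree in the list.
\end{lemm}

\begin{proof}
The canonical bundles are torsion by \cite{Be}. By Lemma \ref{lecover}, we may pass to canonical covers and assume that $K_X$ and $K_Y$ are trivial. One has $q(Y)=q(X)$ by \cite{PS}, and
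$$\Aut^0(Y)\times\Pic^0(Y)\cong\Aut^0(X)\times\Pic^0(X)$$
by \cite{Ro}. The right-hand side is an abelian variety, as $X$ is not uniruled. So there are finitely many possibilities for $\Pic^0(Y)$, hence for the Albanese variety of $Y$.

By the decomposition theorem \cite{Be}, $Y=\widetilde Y/\Gamma$, where $\widetilde Y$ is an abelian threefold or the product of an elliptic curve $E$ and a $K3$ surface $S$, and the finite group $\Gamma$ acts freely. We may assume that $\Gamma\cap\Aut^0(\widetilde Y)$ is trivial. Then $\Gamma$ acts faithfully on $H^*(\widetilde Y,\Z)$, so its order is bounded. It preserves the volume form. If $q(Y)\geq2$, it follows that $\widetilde Y$ is abelian and $\Gamma$ is trivial. Then $Y$ is its own Albanese variety and we are done.

Assume $q(Y)=1$. If $\widetilde Y$ is abelian, the invariant part of $H_1(\widetilde Y,\Q)$ and its $\Gamma$-stable complement define an elliptic curve $E$, an abelian surface $S$, and an isogeny $E\times S\to\widetilde Y$ with kernel killed by $|\Gamma|$. In both cases we get an \'etale cover $\pi:E\times S\to Y$ of bounded degree $d$, with
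$$\pi^*H^{1,0}(Y)=H^{1,0}(E),\qquad \pi^*H^{2,0}(Y)=H^{2,0}(S).$$
Any integral class in $\pi^*H^*(Y,\Q)$ satisfies $d\,x=\pi^*\pi_*x$. In particular $E$ is isogenous to the Albanese variety of $Y$ by an isogeny of bounded degree, so there are finitely many possibilities for $E$.

It remains to bound $S$. Let $T(S)$ be its transcendental lattice. Let $T^2\subset H^2(Y,\Z)/{\rm tors}$ and $T^4\subset H^4(Y,\Z)/{\rm tors}$ be the smallest saturated Hodge substructures whose complexifications contain $H^{2,0}(Y)$ and $H^{3,1}(Y)$, and put $\Lambda(Y)=T^2\oplus T^4(1)$. The map $\pi^*$ embeds $T^2$ in $T(S)$ and $T^4$ in $T(S)\otimes H^2(E,\Z)$, with cokernels killed by $d$. It multiplies the pairing between $T^2$ and $T^4$ by $d$.

The cohomological Fourier-Mukai transform preserves the spaces $\bigoplus_{p-q=i}H^{p,q}$ and the Mukai pairing \cite[Propositions 5.39 and 5.44]{Hu}. On $\Lambda(Y)$ this pairing is, up to sign, the cup-product between the two summands. We thus get a Hodge isometry $\Lambda(Y)_\Q\cong\Lambda(X)_\Q$. This isometry and its inverse have bounded denominators, since the denominators of Mukai vectors on a sixfold are universally bounded. Therefore the discriminant of $T(S)$ is bounded, and the Hodge structure $T(S)\oplus T(S)$ is isomorphic to a sublattice of bounded index of $\Lambda(X)$. By Jordan-Zassenhaus, there are finitely many possibilities for the Hodge structure $T=T(S)$.

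For a given $T$, we bound the intersection forms as in \cite{NN}. The algebra $\End(T)_\Q$ is a totally real field or a CM field \cite{Za}. Two polarizations of $T$ differ by an element of its maximal totally real subfield. The integral polarizations of bounded discriminant correspond to elements of bounded norm in a fixed lattice of this subfield. These form finitely many orbits under the squares of the real units of $\End(T)$. So there are finitely many possibilities for $T(S)$ up to Hodge isometry. Finally, there are only finitely many $K3$ or abelian surfaces with a given transcendental lattice, as they are partners of one another within each of the two classes \cite{BM}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propirr}]
Take the Galois closure of the cover in Lemma \ref{leetale}. A variety has finitely many \'etale covers of bounded degree, so $Y=M/\Gamma$, where $|\Gamma|$ is bounded and $M$ belongs to a finite list of varieties of the same two types. It is enough to see that a given finite group $\Gamma$ has finitely many actions on $M$ up to conjugacy. Since $\Aut(E\times S)=\Aut(E)\times\Aut(S)$ for a $K3$ surface $S$, we need only consider abelian varieties and $K3$ surfaces.

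For an abelian variety $A$, the group of automorphisms fixing the origin is arithmetic, so it has finitely many conjugacy classes of finite subgroups \cite[Theorem 4.3]{PR}. For a given linear part, the actions are classified up to translation by the finite group $H^1(\Gamma,A(\C))$. For a $K3$ surface $S$, the assertion follows from Lemma \ref{lesiegel}, because $\Aut(S)\to O(\Num(S))$ has finite kernel.
\end{proof}

This completes the proof of Theorem \ref{theomain}.

\begin{rema}{\rm
Conversely, $K$-equivalent smooth projective threefolds are connected by flops and are derived equivalent \cite{Br}, \cite{Ka02}. The set of partners of a threefold which is not Calabi-Yau is therefore exactly a finite union of $K$-equivalence classes. By \cite{Le}, a single class can contain infinitely many varieties, so $K$-equivalence cannot be replaced by isomorphism in Theorem \ref{theomain}.}
\end{rema}

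\end{document}
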